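\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\adding}{sum}
\DeclareMathOperator{\ecc}{ecc}
\def\DEF#1{\textbf{\emph{#1}}}

\begin{document}

\title{Near-Linear Algorithms for the Sum of Pairwise Distances\\
and the Diameter in Planar Graphs with Small Faces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the sum of the pairwise distances (the Wiener index) and the diameter of an unweighted plane graph with $n$ vertices in $O(nF\log^2 n)$ deterministic time, where $F$ is the largest size of a bounded face. This is near-linear for all triangulations, quadrangulations and fullerenes. Within the same time we can multiply the distance matrix by a vector and find all eccentricities. The best previous bounds we know of, even for unweighted triangulations, are $\tilde O(n^{5/3})$ for the sum and $\tilde O(n^{3/2})$ for the diameter. We also show that the dependence on $F$ is optimal for the sum: for every $F=n^\gamma$ with $0<\gamma\le 1/3$, a polynomially faster combinatorial algorithm would give a truly subcubic combinatorial algorithm for Boolean matrix multiplication.
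\end{abstract}

\section{Introduction}

Let $G$ be a connected, simple plane graph with $n\ge3$ vertices. Each edge can be traversed in both directions, and each direction has a non-negative integer length. We call $G$ \DEF{unweighted} if all these lengths are $1$. Write $d_G(v,u)$ for the distance from $v$ to $u$. Given vertex weights $\omega\colon V(G)\to\RR$, define
\[
\adding_\omega(u):=\sum_{v\in V(G)}\omega(v)\,d_G(v,u),\qquad
\ecc_\omega(u):=\max_{v\in V(G)}\bigl(\omega(v)+d_G(v,u)\bigr).
\]
Taking $\omega\equiv1$ and adding the first quantity over all $u$ gives the \DEF{sum of the pairwise distances}, $\adding(G)$. For unweighted graphs this is twice the Wiener index of mathematical chemistry. Taking $\omega\equiv0$ in the second quantity gives the eccentricities, and hence the \DEF{diameter} and the radius.

Cabello~\cite{Cabello} broke the quadratic barrier for these problems in planar graphs, with an expected running time of $\tilde O(n^{11/6})$. He doubted that near-linear time is possible and conjectured superlinear conditional lower bounds. Gawrychowski et al.~\cite{GKMSW} lowered the exponent to $5/3$, which is still the best published bound that we know for the sum. For the diameter, Fredslund-Hansen, Mozes and Weimann~\cite{FMW} obtained $\tilde O(n^{8/5})$ time in unweighted graphs, and Zheng and Prigan~\cite{ZP} obtained $\tilde O(n^{3/2})$ time in general.

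We show that for unweighted graphs the answer depends on the size of the faces. If the faces are small, as they are in fullerenes and in meshes, then both problems can be solved in near-linear time. If they are large, then the conjecture holds for the sum, at least for combinatorial algorithms. The upper and lower bounds match, up to subpolynomial factors, for all face sizes up to $n^{1/3}$.

\paragraph{Related work.}
Near-linear algorithms were known for graphs of bounded treewidth~\cite{CK}, and for some planar classes with strong local restrictions. Two examples are the Wiener index of benzenoid systems~\cite{ChK} and the diameter of triangulations and quadrangulations whose inner vertices have degree at least $6$ and $4$, respectively~\cite{CDV}. We need no restriction on the degrees.

The distances from a vertex to the vertices of a face, up to an additive constant, form its \emph{pattern}. Li and Parter~\cite{LP} proved that a face of length $p$ in an unweighted graph has $O(p^3)$ patterns. The tight bound $O(p^2)$ was obtained in~\cite{FMW}, where it is related to the weakly separated collections of Leclerc and Zelevinsky~\cite{LZ}. Mozes, Wallheimer and Weimann~\cite{MWW} showed that adjacent vertices have almost the same pattern, and identified all patterns in near-linear time. Chang and Ophelders~\cite{CO} realized the distances \emph{between} the vertices of a face by a planar graph of size $O(p^2)$. Oh, Postnikov and Speyer~\cite{OPS} drew weakly separated collections in the plane by adding up vertices of a convex polygon. We use their map in Section~\ref{sec:drawing}, with a short direct proof suited to distances.

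\paragraph{Our approach.}
As in~\cite{Cabello}, we divide the graph into pieces and look at each piece from outside. The algorithms of~\cite{Cabello,GKMSW,FMW} spend some time on every pair formed by a vertex and a piece. We avoid considering such pairs.

Suppose that a piece has $r$ vertices and that its holes are bounded by walks of length $O(\sqrt r)$. The vertices outside the piece then have only $O(r)$ patterns. We prove that \emph{identifying the vertices with equal patterns leaves the graph planar}, with the boundary of the hole still on one face. Everything outside the piece can therefore be replaced by a plane graph of size $O(r)$, whose vertices carry the aggregated weights. To pass to a smaller piece we repeat the identification inside this small graph, which takes one multiple-source shortest-path computation. Each level of a recursive division then costs near-linear time.

To state the result, let the \DEF{size} of an edge be the largest among $1$ and its two lengths. Let $|f|$ be the total size of the edges along the facial walk of a face $f$, and define
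\[
\|G\|:=\sum_{e\in E(G)}\operatorname{size}(e)+\sum_{f\text{ bounded face}}|f|^2 .
\]
The outer face is not charged. If $G$ is unweighted and its bounded faces have size at most $F$, then $\|G\|=O(nF)$.

\begin{theorem}\label{thm:main}
Given $G$ and $\omega$, the values $\adding_\omega(u)$ and $\ecc_\omega(u)$ for all vertices $u$ can be computed deterministically in $O(\|G\|\log^2\|G\|)$ time. In particular, the sum of the pairwise distances and the diameter of an unweighted plane graph whose bounded faces have size at most $F$ can be computed in $O(nF\log^2n)$ time.
\end{theorem}

The \DEF{combinatorial BMM hypothesis} states that no combinatorial algorithm multiplies two $m\times m$ Boolean matrices in $O(m^{3-\eps})$ time, for any $\eps>0$. Equivalently, no such algorithm detects a triangle in a graph with $m$ vertices within that time~\cite{VW}. As usual, ``combinatorial'' is an informal term that excludes fast matrix multiplication. Our reduction is unconditional and is stated precisely in Lemma~\ref{le:reduction}.

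\begin{theorem}\label{thm:lower}
Fix $0<\gamma\le1/3$ and $\eps>0$. Under the combinatorial BMM hypothesis, no combinatorial algorithm computes $\adding(G)$ in $O(n^{1+\gamma-\eps})$ time for all unweighted plane graphs with $n$ vertices and faces of size $O(n^\gamma)$.
\end{theorem}

With a simpler hierarchy of pieces, the algorithm also handles arbitrary faces.

\begin{theorem}\label{thm:general}
For every unweighted plane graph, the values of Theorem~\ref{thm:main} can be computed deterministically in $O(n^{3/2}\log n)$ time.
\end{theorem}

We do not settle the case of arbitrary faces: there the exponent for the sum remains between $4/3$ and $3/2$.

\paragraph{Assumptions.}
Arithmetic on the weights $\omega$ takes constant time. All other numbers are integers of $O(\log\|G\|)$ bits. We do not assume that shortest paths are unique. To obtain distances from $u$ instead of distances to $u$, exchange the two lengths of each edge.

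\paragraph{Roadmap.}
Section~\ref{sec:prelim} fixes the notation. Sections~\ref{sec:patterns} and~\ref{sec:drawing} count the patterns of a disc and draw them in the plane. Section~\ref{sec:compress} turns the drawing into a compression algorithm, and Section~\ref{sec:summary} applies it to the outside of a piece. Theorems~\ref{thm:main} and~\ref{thm:general} are proved in Section~\ref{sec:together}, and Theorem~\ref{thm:lower} in Section~\ref{sec:lower}. The last section discusses what remains open.

\section{Notation and preliminaries}\label{sec:prelim}

We write $[k]=\{1,\dots,k\}$, and $\tilde O(\cdot)$ hides polylogarithmic factors.

\paragraph{Graphs.}
Each edge $uv$ consists of the two arcs $u\to v$ and $v\to u$, of lengths $\lambda(u\to v)$ and $\lambda(v\to u)$. We use $|H|$ for the number of edges of a graph $H$.

\paragraph{Planarity.}
Plane graphs are regarded as drawn on the sphere, with one face designated as outer. Each face of a connected plane graph is an open disc bounded by a closed walk. A \DEF{corner} of the face is an occurrence of a vertex in this walk.

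\paragraph{Networks and discs.}
A \DEF{network} is a connected plane graph in which every arc has length $0$ or $1$, and the two lengths of each edge add up to at most $1$. Suppose that a graph has all its lengths in $\{0,1\}$. We turn it into a network by subdividing each edge $uv$ with a vertex $m$ and setting
\begin{equation}\label{eq:subdivide}
\lambda(u\to m)=\lambda(u\to v),\quad \lambda(v\to m)=\lambda(v\to u),\quad \lambda(m\to u)=\lambda(m\to v)=0 .
\end{equation}
The distances between the original vertices do not change.

A \DEF{disc} is a network whose outer face is bounded by a cycle $s_0,\dots,s_{p-1}$ with $p\ge3$. This cycle is the \DEF{boundary}, and its indices are taken in $\ZZ_p$. An \DEF{interval} is a set of cyclically consecutive indices.

\paragraph{Shortest-path trees.}
We use multiple-source shortest paths in the following form.

\begin{theorem}[Klein~\cite{Klein}]\label{thm:mssp}
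For a disc $H$ one can compute in $O(|H|\log|H|)$ time a sequence $T_0,\dots,T_{p-1}$, where $T_i$ is a shortest-path tree to $s_i$. The output consists of $T_0$ and of the lists of arcs that leave and enter the tree at each step. These lists have total length $O(|H|)$.
\end{theorem}

\section{Patterns in a disc}\label{sec:patterns}

In this section and the next two, $H$ is a disc with boundary $s_0,\dots,s_{p-1}$. The \DEF{profile} of a vertex $v$ is the function $f_v\colon\ZZ_p\to\ZZ$ given by $f_v(i)=d_H(v,s_i)$. Two vertices have the same \DEF{pattern} if their profiles differ by a constant. We write $[v]$ for the class of the vertices with the pattern of $v$. For a function $\varphi$ on $\ZZ_p$, its \DEF{increments} are $\Delta\varphi(i)=\varphi(i+1)-\varphi(i)$.

For each edge $uv$, the triangle inequality gives
\begin{equation}\label{eq:edge}
-\lambda(v\to u)\le f_u-f_v\le\lambda(u\to v).
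\end{equation}
Suppose that $[u]\ne[v]$. Then the two lengths of $uv$ add up to exactly $1$, and both bounds in~\eqref{eq:edge} are attained. Name the endpoints so that $\lambda(u\to v)=1$. For $0<t<1$, we can subdivide the edge with a vertex $x$, where $\lambda(u\to x)=t$, $\lambda(x\to v)=1-t$, and the two reverse arcs have length $0$. Since $f_u-f_v$ takes only the values $0$ and $1$, the profile of $x$ is
\begin{equation}\label{eq:point}
f_x=\min\{f_u,\;1-t+f_v\}=(1-t)f_u+tf_v .
\end{equation}
By a \DEF{point} of $H$ we mean a vertex or such an $x$.

A function $\varphi\colon\ZZ_p\to\RR$ is \DEF{unimodal} if there are no distinct $a,b,c,d$, in this cyclic order, with
\begin{equation}\label{eq:alternate}
\max\{\varphi(a),\varphi(c)\}<\min\{\varphi(b),\varphi(d)\}.
\end{equation}
The next lemma is the usual crossing argument, as in~\cite{LP}. It is important for us that it also holds for points inside edges.

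\begin{lemma}\label{le:unimodal}
For any two points $x,y$ of $H$, the function $f_x-f_y$ is unimodal.
\end{lemma}
\begin{proof}
Subdivide $H$ so that $x$ and $y$ are vertices; this changes no profile. Suppose that $\varphi=f_x-f_y$ satisfies~\eqref{eq:alternate}. Take shortest paths from $x$ to $s_a$ and $s_c$, and from $y$ to $s_b$ and $s_d$. The first two form a connected subgraph, and so do the last two. Since $s_a,s_b,s_c,s_d$ appear in this order on the outer face, the two subgraphs share a vertex. By symmetry, assume that it lies on the paths to $s_a$ and $s_b$. Exchanging the two paths after that vertex gives $f_x(b)+f_y(a)\le f_x(a)+f_y(b)$. This says that $\varphi(b)\le\varphi(a)$, a contradiction.
\end{proof}

\begin{lemma}\label{le:increments}
If $\varphi$ is unimodal and not constant, then $\ZZ_p$ can be partitioned into two intervals such that $\Delta\varphi\ge0$ on one and $\Delta\varphi\le0$ on the other.
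\end{lemma}
\begin{proof}
Merge consecutive indices with equal values. If the claim fails, then $\varphi$ has at least two local maxima and two local minima. Let $b$ be a lowest local maximum, let $a$ and $c$ be the local minima next to it, and let $d$ be another local maximum. These satisfy~\eqref{eq:alternate}.
\end{proof}

To count the patterns we use the following bound. It goes back to~\cite{LZ}, and~\cite[Lemma~1]{FMW} gives a short proof.

\begin{theorem}[\cite{LZ,FMW}]\label{thm:LZ}
Let $\mathcal F\subseteq\{0,1\}^p$ be a family of vectors with exactly $k$ ones each. Suppose that no difference of two vectors of $\mathcal F$ contains $+1,-1,+1,-1$ as a subsequence. Then $|\mathcal F|\le k(p-k)+1$.
\end{theorem}

\begin{lemma}\label{le:count}
The vertices of $H$ have at most $p^2/4+1$ patterns.
\end{lemma}
\begin{proof}
Assign to $v$ the vector with entries $\Delta f_v(i)+\lambda(s_{i+1}\to s_i)$. By the triangle inequality along the edge $s_is_{i+1}$, each entry is $0$ or $1$. The vector determines the pattern. The increments add up to zero, so the number of ones is the same for all $v$. By Lemmas~\ref{le:unimodal} and~\ref{le:increments}, Theorem~\ref{thm:LZ} applies.
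\end{proof}

\section{Drawing the patterns}\label{sec:drawing}

Let $\Gamma$ be the simple graph whose vertices are the classes $[v]$, and in which $[u]\ne[v]$ are adjacent whenever $uv$ is an edge of $H$. The classes need not induce connected subgraphs, so $\Gamma$ is not obtained just by contracting edges. We show that it is planar by giving coordinates.

For $i=0,\dots,p-1$, let $q_i=(i,i^2)$. These are the vertices of a strictly convex polygon, in cyclic order. Following~\cite{OPS}, define the linear map
\begin{equation}\label{eq:pi}
\pi(\varphi):=\sum_{i\in\ZZ_p}\Delta\varphi(i)\,q_i=\sum_{i\in\ZZ_p}\varphi(i)\,(q_{i-1}-q_i)\in\RR^2 .
\end{equation}
It vanishes on constant functions.

\begin{lemma}\label{le:nonzero}
If $\varphi$ is unimodal and not constant, then $\pi(\varphi)\ne0$.
\end{lemma}
\begin{proof}
Let $I$ and $J$ be the intervals of Lemma~\ref{le:increments}. The increments on $I$ add up to some $\mu>0$, and those on $J$ add up to $-\mu$. Thus $\pi(\varphi)/\mu$ is a point of the convex hull of $\{q_i\mid i\in I\}$ minus a point of the convex hull of $\{q_j\mid j\in J\}$. These two hulls are disjoint.
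\end{proof}

Draw each class $[v]$ at $\pi(f_v)$ and each edge of $\Gamma$ as a straight segment. For $i\in\ZZ_p$, let $R_i$ be the open ray
\[
R_i:=\{\pi(f_{s_i})+t\,(q_i-q_{i-1})\mid t>0\}.
\]

\begin{lemma}\label{le:drawing}
This is a planar drawing of $\Gamma$. The rays $R_0,\dots,R_{p-1}$ are disjoint from the drawing and from each other, and they meet any sufficiently large circle in this cyclic order.
\end{lemma}
\begin{proof}
By~\eqref{eq:point} and linearity, the drawing is the set of all $\pi(f_x)$, where $x$ is a point of $H$. By Lemmas~\ref{le:unimodal} and~\ref{le:nonzero}, $\pi(f_x)=\pi(f_y)$ implies $\Delta f_x=\Delta f_y$. In particular, different classes are drawn at different places.

Let $x$ lie inside an edge $uv$ with $[u]\ne[v]$ and $\lambda(u\to v)=1$. The function $f_u-f_v$ is unimodal and takes exactly the values $0$ and $1$, so it is the indicator function of a proper, nonempty interval. By~\eqref{eq:point}, exactly two entries of $\Delta f_x$ are not integers. There are two ways to round one of them up and the other one down, and they give $\Delta f_u$ and $\Delta f_v$. Hence $\Delta f_x$ determines the pair $\{[u],[v]\}$. It follows that the interior of a segment contains no vertex and meets no other segment.

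Now consider the rays. Let $\one_i$ be the indicator function of $\{i\}$. By~\eqref{eq:pi}, the points of $R_i$ are $\pi(f_{s_i}-t\one_i)$ with $t>0$. Let $y$ be a point of $H$ and let $\varphi=f_{s_i}-f_y$. For every $k$ we have $f_y(k)\le f_y(i)+f_{s_i}(k)$, and therefore
\[
\varphi(k)\ge-f_y(i)=\varphi(i).
\]
So $\varphi$ attains its minimum at $i$.

Decreasing a unimodal function at a minimum keeps it unimodal. Indeed, in a quadruple satisfying~\eqref{eq:alternate} after the change, that index could only be $a$ or $c$, and then the same quadruple would satisfy~\eqref{eq:alternate} before the change. Thus $\varphi-t\one_i$ is unimodal. It has a strict minimum, so it is not constant. By Lemma~\ref{le:nonzero}, the ray $R_i$ avoids $\pi(f_y)$.

Similarly, for $i\ne j$ the function $f_{s_i}-f_{s_j}$ attains its minimum at $i$ and its maximum at $j$. Decreasing it at $i$ and increasing it at $j$ gives a unimodal function that is not constant. Hence $R_i$ and $R_j$ are disjoint. Finally, the directions of the rays are the consecutive edge vectors of a strictly convex polygon, which gives their cyclic order.
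\end{proof}

\section{Compressing a disc}\label{sec:compress}

We first compute the coordinates, and then give lengths to the edges of $\Gamma$.

\begin{lemma}\label{le:coordinates}
The points $\pi(f_v)$, for all vertices $v$ of $H$, can be computed in $O(|H|\log|H|)$ time.
\end{lemma}
\begin{proof}
By~\eqref{eq:pi}, it suffices to compute $\sum_ic_if_v(i)$ for all $v$, for given integers $c_0,\dots,c_{p-1}$. Let $C_i=\sum_{j<i}c_j$. We go through the trees of Theorem~\ref{thm:mssp}. To pass from $T_{i-1}$ to $T_i$, we first delete the leaving arcs and then insert the entering arcs, so we always have a rooted forest.

Let $\delta(v)$ be the length of the path from $v$ to its root in the current forest. Deleting the arc from $x$ to its parent adds $-\delta(x)$ to $\delta$ on the subtree of $x$. Inserting an arc $x\to y$ adds $\lambda(x\to y)+\delta(y)$ on the tree rooted at $x$. While building $T_i$ we also maintain values $\alpha(v)$, initially zero, such that
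\[
\sum_{j<i}c_jf_v(j)=\alpha(v)+C_i\,\delta(v).
\]
Whenever $\eta$ is added to $\delta$ on a subtree, we add $-C_i\eta$ to $\alpha$ on that subtree. Once the forest equals $T_i$ we have $\delta(v)=f_v(i)$, so the same identity holds with $i+1$ in place of $i$. Euler-tour trees support links, cuts, additions on a subtree and reading a value in $O(\log|H|)$ time each~\cite{Tarjan}. We perform $O(|H|)$ such operations.
\end{proof}

\begin{theorem}\label{thm:compress}
Given a disc $H$ with boundary $s_0,\dots,s_{p-1}$, we can compute in $O(|H|\log|H|)$ time a disc $H'$ and integers $o(v)\ge0$, for $v\in V(H)$, with the following properties.
\begin{itemize}
\item $H'$ has the same boundary as $H$, with the same lengths. Its other vertices are the classes $[v]$. There are at most $\min\{|V(H)|,\,p^2/4+1\}$ of them, and $|H'|=O(|V(H')|)$.
\item For all $v\in V(H)$ and all $i,j\in\ZZ_p$,
\[
d_H(v,s_i)=o(v)+d_{H'}([v],s_i)\qquad\text{and}\qquad d_H(s_j,s_i)=d_{H'}(s_j,s_i).
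\]
\end{itemize}
\end{theorem}
\begin{proof}
Let $o(v)=\min_if_v(i)$, and let $g_{[v]}=f_v-o(v)$. This function depends only on the class, and its minimum is $0$. For each edge $uv$ with $[u]\ne[v]$, set
\begin{equation}\label{eq:length}
\lambda([u]\to[v]):=\lambda(u\to v)-o(u)+o(v)=\max_i\bigl(g_{[u]}(i)-g_{[v]}(i)\bigr).
\end{equation}
The equality holds because the upper bound in~\eqref{eq:edge} is attained. The last expression depends only on the two classes. It is non-negative, as we see by taking $i$ with $g_{[v]}(i)=0$. The middle expression shows that the two lengths of the edge are integers adding up to $1$.

Take the drawing of Lemma~\ref{le:drawing} and a large circle around it. Place $s_i$ where $R_i$ meets the circle, and draw the boundary cycle along the circle. Join $s_i$ to $[s_i]$ along $R_i$, by an edge with both lengths $0$. The result is a simple plane graph, and it is a disc $H'$. Its size is as claimed by Lemma~\ref{le:count}.

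Put $g_{s_j}=f_{s_j}$. This equals $g_{[s_j]}$, because $o(s_j)=0$. Every arc $x\to y$ of $H'$ satisfies $g_x\le\lambda(x\to y)+g_y$, and $g_{s_i}(i)=0$. Hence $d_{H'}(x,s_i)\ge g_x(i)$ for every vertex $x$ of $H'$.

For the reverse inequality, take a shortest path in $H$ from $v$ to $s_i$. The quantities $\lambda(x\to y)-o(x)+o(y)$ along this path add up to $f_v(i)-o(v)$. For an arc inside a class this quantity is non-negative by~\eqref{eq:edge}, because there $f_x-f_y=o(x)-o(y)$. Dropping such arcs, we obtain a walk from $[v]$ to $[s_i]$ of length at most $g_{[v]}(i)$. Together with the edges of length zero, this proves both distance formulas.

One shortest-path computation gives all the values $o(v)$. Lemma~\ref{le:coordinates} gives the coordinates, and sorting them gives the classes. Sorting the segments and rays around each class by direction gives the embedding of $H'$.
\end{proof}

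\section{Summarizing the outside of a piece}\label{sec:summary}

Let $K$ be a network, and let $U\subseteq V(K)$ be a set of vertices with weights $\omega$. Let $P$ be a connected subgraph of $K$. A \DEF{summary} of $P$ is a network $N$ that contains $P$, with the same embedding, together with a vertex $x(v)\in V(N)$ and an integer \DEF{delay} $t(v)\ge0$ for each $v\in U$, such that
\begin{equation}\label{eq:summary}
d_K(v,u)=t(v)+d_N(x(v),u)\qquad\text{for all }v\in U\text{ and }u\in V(P).
\end{equation}
We do not store $x(\cdot)$ or $t(\cdot)$. For each vertex $x$ of $N$ we store only
\[
W(x)=\sum_{x(v)=x}\omega(v),\qquad S(x)=\sum_{x(v)=x}\omega(v)\,t(v),\qquad M(x)=\max_{x(v)=x}\bigl(\omega(v)+t(v)\bigr),
\]
where the empty maximum is $-\infty$. By~\eqref{eq:summary}, for each $u\in V(P)$ we have
\begin{equation}\label{eq:answer}
\begin{aligned}
\sum_{v\in U}\omega(v)\,d_K(v,u)&=\sum_{x\in V(N)}\bigl(S(x)+W(x)\,d_N(x,u)\bigr),\\
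\max_{v\in U}\bigl(\omega(v)+d_K(v,u)\bigr)&=\max_{x\in V(N)}\bigl(M(x)+d_N(x,u)\bigr).
\end{aligned}
\end{equation}
The network $K$ itself, with $x(v)=v$ and $t(v)=0$, is a summary of each of its connected subgraphs.

\begin{lemma}\label{le:descend}
Let $N$ be a summary of $P$, and let $Q$ be a connected subgraph of $P$ whose facial walks have length at least $3$. In $O(|N|\log|N|)$ time we can compute a summary $N'$ of $Q$ with the following properties.
\begin{itemize}
\item A face of $Q$ that contains no edge of $N$ contains no edge of $N'$.
\item A face of $Q$ whose facial walk has length $p$ contains $O(p^2)$ edges of $N'$.
\item $|V(N')|\le|V(N)|+2|Q|$ and $|N'|=O(|V(N')|+|Q|)$.
\end{itemize}
\end{lemma}
\begin{proof}
We treat the faces of $Q$ that contain edges of $N$ one after another. Let $f$ be such a face. Cut $N$ along the facial walk of $f$, making a separate copy of the vertex at each corner and of each occurrence of an edge. The part drawn in $f$, together with these copies, is a disc $H$. Apply Theorem~\ref{thm:compress} to $H$, and glue $H'$ into $f$ in place of $H$.

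Consider a walk that ends in $V(Q)$, and split it at the vertices of $Q$. Each part that runs inside $f$ corresponds to a walk in the disc that ends on the boundary. It also starts on the boundary, unless it is the first part. By Theorem~\ref{thm:compress}, the replacement therefore preserves the distance to any $u\in V(Q)$ from each vertex that is not inside $f$. For a vertex $x$ inside $f$, the old distance from $x$ to $u$ is $o(x)$ plus the new distance from $[x]$ to $u$.

Thus~\eqref{eq:summary} continues to hold for $Q$ if each $v$ placed at such an $x$ is moved to $[x]$ and its delay is increased by $o(x)$. We record this by adding $W(x)$ to $W([x])$, adding $S(x)+o(x)W(x)$ to $S([x])$, and replacing $M([x])$ by $\max\{M([x]),M(x)+o(x)\}$.

The facial walks of $Q$ have total length $2|Q|$, so the discs have $O(|N|)$ edges in total. The bounds on time and size follow from Theorem~\ref{thm:compress}.
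\end{proof}

\section{Sum of distances and diameter in planar graphs}\label{sec:together}

\paragraph{Filling the faces.}
We first reduce the problem to triangulations. This is the only step where the sizes of the faces enter.

\begin{lemma}\label{le:fill}
In $O(\|G\|)$ time we can construct a simple plane triangulation $T$ with $O(\|G\|)$ vertices and lengths in $\{0,1\}$, such that $V(G)\subseteq V(T)$ and $d_T=d_G$ on $V(G)$.
\end{lemma}
\begin{proof}
Replace each edge of size $\sigma$ by a path of $\sigma$ edges with lengths in $\{0,1\}$, keeping the total length in each direction. All arcs added from now on have length $1$.

Let $w_0,\dots,w_{m-1}$ be the facial walk of a face. \emph{Adding a ring} means drawing a cycle $w'_0,\dots,w'_{m-1}$ inside the face and joining each $w'_i$ to $w_i$ and $w_{i+1}$. The map $w'_i\mapsto w_i$ sends each new arc to a vertex or to an arc of length at most $1$. So adding a ring changes no distance between old vertices.

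In each bounded face of size $m$, add $m$ nested rings and a central vertex adjacent to the innermost ring. A path that crosses the face through the center has length at least $2m$, so it is not a shortcut. This adds $O(m^2)$ vertices.

In the outer face, add a single ring. We now have a triangulated topological disc bounded by a cycle without chords. Glue a mirror copy of it along that cycle, giving length $1$ to all new arcs. Folding the copy onto the original does not lengthen any walk, so distances are again preserved. The result is a simple triangulation.
\end{proof}

\paragraph{Divisions.}
Let $T$ be a simple plane triangulation with $\nu\ge4$ vertices. A \DEF{piece} is a connected subgraph with at least one edge. Its \DEF{boundary vertices} are those incident to an edge of $T$ outside the piece. Its \DEF{holes} are those of its faces that are not faces of $T$.

\begin{theorem}[Klein, Mozes and Sommer~\cite{KMS}]\label{thm:division}
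Let $r_i=2^ir_0$, where $r_0$ is a sufficiently large constant. In $O(\nu\log\nu)$ time we can list families $\mathcal P_0,\dots,\mathcal P_L=\{T\}$ of pieces, with $r_L=O(\nu)$, that have the following properties.
\begin{itemize}
\item $\mathcal P_i$ consists of $O(\nu/r_i)$ pieces, which together cover all edges of $T$.
\item Each piece of $\mathcal P_i$ has $O(r_i)$ vertices, $O(\sqrt{r_i})$ boundary vertices and $O(1)$ holes.
\item For $i<L$, each piece of $\mathcal P_i$ is a subgraph of a designated piece of $\mathcal P_{i+1}$, its parent.
\end{itemize}
\end{theorem}

We need short facial walks, and not only few boundary vertices. In a triangulation the two go together.

\begin{lemma}\label{le:walks}
If a piece $P$ of $T$ has $b$ boundary vertices and $h$ holes, then the facial walks of its holes have total length $O(b+h)$.
\end{lemma}
\begin{proof}
Call a corner of a hole \emph{open} if some edge of $T$ outside $P$ leaves the vertex through that corner. Suppose that two consecutive corners, at $x$ and $y$, are not open. Then the triangle of $T$ on that side of $xy$ has all its edges in $P$. It is thus a face of $P$, and it cannot be a hole. So at least half of the corners of the holes are open.

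Put a new vertex in each hole and join it to the open corners of that hole. Together with the boundary vertices, this gives a plane multigraph $B$ with at most $b+h$ vertices. Two parallel edges of $B$ form a closed curve that meets $P$ in a single vertex $x$ and has vertices of $P$ on both sides. Since $T-x$ is connected, each side contains a boundary vertex other than $x$. Hence no two parallel edges of $B$ bound a region free of vertices. By Euler's formula, $B$ has $O(b+h)$ edges.
\end{proof}

\paragraph{Working over all pieces.}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Construct the triangulation $T$ of Lemma~\ref{le:fill}, which has $\nu=O(\|G\|)$ vertices, and the families of Theorem~\ref{thm:division}. Let $K$ be the network obtained from $T$ by the subdivision~\eqref{eq:subdivide}, and let $U=V(G)$. We identify each piece with its subdivision, whose facial walks have length at least $4$.

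Start with $K$ as the summary of the piece $T$. For $i=L-1,\dots,0$, compute a summary of each piece of $\mathcal P_i$ from the summary of its parent, using Lemma~\ref{le:descend}.

A face of a piece that is a face of $T$ is also a face of all its ancestors, so it stays empty throughout. By Lemma~\ref{le:walks}, the holes of a piece of $\mathcal P_i$ have facial walks of total length $O(\sqrt{r_i})$. Therefore its summary has $O(r_i)$ edges. Computing the summaries for $\mathcal P_i$ thus takes time
\[
O(\nu/r_i)\cdot O(r_{i+1}\log\nu)=O(\nu\log\nu),
\]
and there are $O(\log\nu)$ levels.

Each vertex $u$ of $G$ belongs to some piece of $\mathcal P_0$, whose summary has constant size. From it we obtain $\adding_\omega(u)$ and $\ecc_\omega(u)$ in constant time, using~\eqref{eq:answer}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Now we neither fill the faces nor use separators. Let $K$ be the subdivision~\eqref{eq:subdivide} of $G$, and let $U=V(G)$. The top piece is a spanning tree of $G$, with summary $K$. A tree with $r\ge2$ edges can be split in linear time into two edge-disjoint subtrees with at most $2r/3$ edges each. We split recursively down to single edges, and apply Lemma~\ref{le:descend} to each subdivided subtree.

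A subtree with $r$ edges has one face, with a facial walk of length $O(r)$. So the summary computed for it has $O(r^2)$ edges. The summary also has $O(n)$ edges, by the last item of Lemma~\ref{le:descend} and because the sizes of the ancestors form a geometrically decreasing sequence.

For each $j$, the subtrees whose number of edges lies in $\bigl((3/2)^{j-1},(3/2)^j\bigr]$ are pairwise edge-disjoint. Summing over $r=(3/2)^j$, the running time is
\[
\sum_rO\Bigl(\frac nr\,\min\{n,r^2\}\log n\Bigr)=O(n^{3/2}\log n).
\]
The answers are read from the summaries of the single edges, as before.
\end{proof}

\section{A matching lower bound}\label{sec:lower}

All graphs in this section are undirected. An edge of length $\ell$ stands for a path of $\ell$ unit edges. We encode a matrix in a grid, as done by Gavoille et al.~\cite{GPPR} and by Abboud and Dahlgaard~\cite{AD}. The use of a mirrored second grid also comes from~\cite{AD}. Here the two grids provide competing routes.

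Let $k\ge2$ and $C\in\{0,1\}^{k\times k}$. The graph $X_C$ has vertices $(x,y)$, with column $x\in[k+1]$ and row $y\in\{0,\dots,k\}$. Vertical grid edges have length $4k$. Horizontal grid edges in row $y$ have length $h_y=4k-2y$. Whenever $C[i,l]=1$, there is a diagonal from $(i,l-1)$ to $(i+1,l)$ of length $4k+h_l-1$. For $i,l\in[k]$, define
\[
a_i=(i,0),\qquad b_l=(k+1,l),\qquad \beta(i,l)=4kl+(k+1-i)h_l\le8k^2 .
\]

\begin{lemma}\label{le:grid}
The distance from $a_i$ to $b_l$ in $X_C$ is $\beta(i,l)-C[i,l]$.
\end{lemma}
\begin{proof}
The upper bound is given by the path along column $i$ and row $l$, using the diagonal at its bend if it exists.

For the lower bound, regard a diagonal between rows $y-1$ and $y$ as a vertical move together with a horizontal move in row $y$ of cost $h_y-1$. A path needs at least $k+1-i$ horizontal moves. Let $l+z$ be the largest row that it visits. Each horizontal move then costs at least $h_l-2z-1$.

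If the path makes more than $l$ vertical moves, then it makes at least $l+2\max\{z,1\}$ of them. Its length is then at least $\beta(i,l)+8k\max\{z,1\}-k(2z+1)>\beta(i,l)$.

Otherwise the row never decreases along the path. Each horizontal move costs at least $h_l$, except for at most one diagonal into row $l$, and moves in earlier rows cost at least $h_l+1$. So the length is at least $\beta(i,l)-1$. Equality requires exactly $k+1-i$ horizontal moves, all in row $l$, the first of which is a diagonal. That diagonal starts in column $i$, so $C[i,l]=1$.
\end{proof}

\begin{lemma}\label{le:reduction}
Let $A,B\in\{0,1\}^{k\times k^2}$ and $C\in\{0,1\}^{k\times k}$. In $O(k^3)$ time we can construct sixteen unweighted plane graphs $G_1,\dots,G_{16}$, each with $\Theta(k^3)$ vertices and all faces of size $O(k)$, such that
\[
\sum_{i,l,j}C[i,l]\,A[i,j]\,B[l,j]=\frac12\sum_{c=1}^{16}\sigma_c\adding(G_c),
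\]
where the signs $\sigma_c\in\{-1,+1\}$ do not depend on the input.
\end{lemma}
\begin{proof}
Let $\Lambda=15k^2$. Draw $X_C$ and a mirror copy of $X_0$, the grid without diagonals. Join the two copies of $a_i$ by a path $P_i$ of length $\Lambda$, and the two copies of $b_l$ by a path $Q_l$ of length $\Lambda$. The \emph{height} of a vertex on one of these paths is its distance along the path from the end in $X_C$. At each height strictly between $0$ and $\Lambda$ that is a multiple of $k$, join $P_i$ to $P_{i+1}$ and $Q_l$ to $Q_{l+1}$ by \emph{rungs} of length $4k$, for all $i,l<k$. This is a plane graph with $\Theta(k^3)$ vertices.

Let $u\in P_i$ and $v\in Q_l$ have heights $s,t\in[5k^2,10k^2]$. We claim that
\begin{equation}\label{eq:routes}
d(u,v)=\beta(i,l)+\min\{s+t-C[i,l],\;2\Lambda-s-t\}.
\end{equation}
The two routes that go straight to one of the grids give the upper bound, which is at most $\Lambda+8k^2=23k^2$. Every path from $u$ to $v$ meets a grid. If it meets both, then its changes of height alone amount to at least $25k^2$. Suppose that it meets only $X_C$. Then it uses at least $s+t$ edges of the paths $P_{i'}$ and $Q_{l'}$. Contract these paths, and replace each rung by the parallel grid edge, which also has length $4k$. What remains is a walk from $a_i$ to $b_l$ in $X_C$, to which Lemma~\ref{le:grid} applies. The case of $X_0$ is symmetric. This proves~\eqref{eq:routes}.

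All faces have size $O(k)$, except the one between $P_k$ and $Q_1$ and the one between $Q_k$ and $P_1$. Each of these two has size $m=O(k^2)$. Inside each, draw $\lceil m/k\rceil$ nested copies of its boundary cycle and a central vertex. At every $k$th position along the cycle, join consecutive cycles by paths of length $k$, and join the innermost cycle to the center in the same way. As in Lemma~\ref{le:fill}, no distance changes. We have added $O(m^2/k)=O(k^3)$ vertices, and now all faces have size $O(k)$. Call this graph $Y_C$.

For $\eta\in\{0,1\}$, let $U$ contain the vertex of $P_i$ at height $5k^2+j$ whenever $A[i,j]=1$. Let $V_\eta$ contain the vertex of $Q_l$ at height $10k^2-j'+\eta$ whenever $B[l,j']=1$. By~\eqref{eq:routes}, the distance between two such vertices is smaller by one in $Y_C$ than in $Y_0$ if $C[i,l]=1$ and $j\le j'-\eta$. In all other cases it is the same. Writing $D(Y,V)=\sum_{u\in U,\,v\in V}\bigl(d_Y(u,v)+2\bigr)$, we obtain
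\[
\sum_{i,l,j}C[i,l]A[i,j]B[l,j]=\bigl(D(Y_0,V_0)-D(Y_C,V_0)\bigr)-\bigl(D(Y_0,V_1)-D(Y_C,V_1)\bigr).
\]
Finally, let $Y^Z$ be the graph $Y$ with a pendant vertex attached to each vertex of $Z$. This at most triples the size of each face, and
\[
2D(Y,V)=\adding(Y^{U\cup V})-\adding(Y^U)-\adding(Y^V)+\adding(Y).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We count the triangles of a graph with $m$ vertices. Let $k=\lceil m^\gamma\rceil$. Splitting the adjacency matrix into blocks, six times the number of triangles is a sum of $O(m^3/k^4)$ expressions of the form in Lemma~\ref{le:reduction}. Arrange them in groups of $\lceil k^{1/\gamma-3}\rceil$, padding the last group with zero matrices.

Fix a group and an index $c\in[16]$. Connect the graphs $G_c$ of that group into a chain with bridges, placing the two bridges at each graph in different faces. The chain has $n=\Theta(k^{1/\gamma})=\Theta(m)$ vertices and faces of size $O(k)=O(n^\gamma)$. The total distance between vertices in different graphs of the chain can be computed in $O(n)$ time: run a breadth-first search from each endpoint of a bridge inside its own graph, and take prefix sums along the chain. Thus the sum of the pairwise distances of the chain yields the total of $\adding(G_c)$ over the group.

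There are $O(m^3/(kn))$ groups. With an algorithm that runs in $O(n^{1+\gamma-\eps})$ time, the overall time would be $O\bigl(m^3(n^{-\eps}+1/k)\bigr)=O(m^{3-\min\{\eps,\gamma\}})$. This contradicts the hypothesis.
\end{proof}

\section{Discussion}

The algorithm uses little about the quantities being computed. It only needs aggregates that can be merged and shifted by a delay. For example, it computes $\sum_v\omega(v)\,z^{d_G(v,u)}$ for a given $z$, or any fixed moment of the distances, for all $u$ and in the same number of arithmetic operations.

For the third problem of~\cite{Cabello}, counting the pairs at distance at most $\delta$, we can store how many vertices have each delay $0,\dots,\delta$. This takes $\tilde O((\delta+1)\|G\|)$ time. We do not know a near-linear algorithm for large $\delta$, even in triangulations.

The main question left open is the complexity of the sum in unweighted planar graphs with arbitrary faces. We conjecture that $\tilde O(n^{4/3})$ time is possible, which would match Theorem~\ref{thm:lower}. By Theorem~\ref{thm:main}, this bound already holds when the bounded faces have size at most $n^{1/3}$. With larger faces, many pieces can each see $\Theta(n)$ patterns, so the summaries could no longer be stored explicitly.

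Lemma~\ref{le:drawing} also relies on the sphere. It would be interesting to know whether the Wiener index of a triangulated torus can be computed in near-linear time.

\end{document}
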